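\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}\newcommand{\cF}{\mathcal F}\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sur}{Sur}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Id}{Id}\DeclareMathOperator{\ia}{ia}
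\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\subjclass[2020]{11R29, 11R27, 11R58, 14H30, 20C11}
\title{Arakelov class groups at bad primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bartel and Lenstra recast the Cohen--Lenstra--Martinet heuristics as the rule that an Arakelov class group is weighted by the inverse size of its automorphism group. We show that this rule, confined to modules with a prescribed first syzygy, also governs the primes dividing the order of the Galois group. For every finite group $G$ and odd prime $p$, this determines the joint distribution of class groups and unit groups, as $\Z_p[G]$-modules, in families of $G$-extensions of $\F_q(t)$ with $q$ large and $q\not\equiv1\bmod p$.
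\end{abstract}
\maketitle

\section{Introduction}\noindent
The Cohen--Lenstra--Martinet heuristics \cite{CL,CM} describe the class group of a random Galois extension with group $G$ only at ``good'' primes $p$, those at which the relevant factor of $\Z_p[G]$ is a maximal order. Bartel and Lenstra \cite{BL20} showed that at these primes the heuristics say that the dual of the Arakelov class group is distributed with weights $1/\#\Aut$. The automorphism groups in question are infinite, and their sizes are compared by the index $\ia(A,A')$ constructed in \cite{BL17}, which plays the part of $\#\Aut A'/\#\Aut A$.

That index is defined for modules over $\Z_p[G]$ whether or not $p$ divides $\#G$. The present paper shows that it gives the correct probabilities at the bad primes as well. These are also the only primes at which the local Galois module structure of the units can vary. Our main result is Theorem~\ref{thm:main}, and we begin with a special case.

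Throughout, $G$ is a finite group and $p$ is an odd prime. We put $\Lambda=\Z_p[G]$ and $\Sigma=\sum_{g\in G}g$. Modules are finitely generated left $\Lambda$-modules, a \emph{lattice} is a module that is $\Z_p$-free, and $N^*=\Hom(N,\Z_p)$. A prime power $q$ is \emph{allowed} if it is coprime to $p\cdot\#G$ and $q\not\equiv1\bmod p$. Let $K$ be $\Q$, or $\F_q(t)$ with $q$ allowed. A \emph{real $G$-field} is a Galois extension $F\subset\bar K$ of $K$ in which $\infty$ splits completely, together with an isomorphism $\Gal(F/K)\cong G$. Let $\cO_F$ be the integral closure of $\Z$ or $\F_q[t]$ in $F$, with class group $\Cl_F$. We write $A_F$ for the tensor product of $\Z_p$ with the Pontryagin dual of the Arakelov class group of $F$ (see Section~\ref{sec:arakelov}). There is an exact sequence
\[
0\to\Hom(\Cl_F,\Q_p/\Z_p)\to A_F\to\Hom(\cO_F^\times,\Z_p)\to0,
\]
so $A_F$ determines both $\Z_p\otimes\Cl_F$ and $\Z_p\otimes\cO_F^\times$.

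If $G$ is written as a quotient of a free group of rank $n$ by a subgroup $R$, then $N=\Z_p\otimes R^{\rm ab}$ is called a \emph{relation module} of $G$. Let $\cM$ be the set of isomorphism classes of modules $A$ with $\Sigma A=0$ that, for some such presentation, fit in an exact sequence $0\to N^*\to\Lambda^n\to A\to0$.

\begin{theorem}\label{thm:special}
Let $\cC$ be a set of conjugacy classes of non-trivial cyclic subgroups of $G$ of order prime to $p$, which together generate $G$.
\begin{enumerate}[leftmargin=*,label={\upshape(\alph*)}]
\item There is a unique probability measure $\PP$ on $\cM$ such that $\PP(A)=\ia(A,A')\PP(A')$ for all $A$, $A'\in\cM$.
\item For $\mathbf d=(d_C)_{C\in\cC}$, let $\cF=\cF_q(\mathbf d)$ be the set of real $G$-fields over $\F_q(t)$ whose non-trivial inertia groups all belong to classes in $\cC$, and for which the places with inertia class $C$ have total degree $d_C$. For every $\epsilon>0$ there is a number $T$ such that
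\begin{equation}\label{eq:close}
\sum_{A\in\cM}\left|\frac{\#\{F\in\cF:A_F\cong A\}}{\#\cF}-\PP(A)\right|<\epsilon
\end{equation}
whenever $q\ge T$ is allowed, all $d_C$ are at least $T$, and $\cF\ne\emptyset$.
\end{enumerate}
\end{theorem}\noindent
The theorem applies, for instance, to the Galois closures of extensions of degree $n$ with square-free discriminant, at every odd prime $p$. The limits in $q$ and in $\mathbf d$ may be taken in either order. We record two explicit values of $\PP$, writing $\eta_k=\prod_{i=1}^k(1-p^{-i})$.

\begin{corollary}\label{cor:values}
In the situation of Theorem~\ref{thm:special}:
\begin{enumerate}[leftmargin=*,label={\upshape(\alph*)}]
\item the limiting probability that $p\nmid\#\Cl_F$ is
\[
\frac1{\eta_\infty}\prod_S\prod_{i\ge1}\left(1-\frac{\#H^2(G,S)}{\#Z^1(G,S)\cdot(\#\End S)^i}\right),
\]
where $S$ runs over the simple modules and $Z^1$ is the group of $1$-cocycles;
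\item if $G$ is dihedral of order $2p$, then the limiting probability that $F$ has a unit whose conjugates generate a subgroup of $\cO_F^\times$ of finite index prime to $p$ is
\[
\sum_{k\ge0}\frac{\eta_\infty}{p^{k(k+2)}\eta_k\eta_{k+2}}\cdot\frac{p^2-1}{p^{k+2}-1},
\]
which for $p=3$ equals $0.9620\ldots$.
\end{enumerate}
\end{corollary}\noindent
We call a place \emph{bad} if its ramification index is divisible by $p$. If $F$ has $r$ bad places, then $A_F$ needs at least $r$ generators, so there can be no limiting distribution in a family in which $r$ tends to infinity. We therefore fix the number of bad places and their local behaviour. This requires some terminology.

{\it Local types.} A \emph{local type} in $G$ is a pair $(I,\sigma)$, where $I$ is a subgroup of $G$ and $\sigma\in{\rm N}_G(I)/I$. A place of $K$ has this type in $F$ if some place above it has inertia group $I$ and Frobenius $\sigma$. To a local type we attach the group
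\[
\Gamma=\{(g,k)\in{\rm N}_G(I)\times\Z:gI=\sigma^k\}\cong I\rtimes\Z
\]
with its projection to $G$. A list $\tau=(I_i,\sigma_i)_{i=1}^r$ of local types is \emph{admissible} if no surjection from $G$ to a group of order $p$ is trivial on all $I_i$.

{\it Relation modules.} A \emph{presentation} for $\tau$ is a surjection to $G$ from a free product $\Pi=\Gamma_1*\dots*\Gamma_r*\Z^{*n}$ that extends the projections $\Gamma_i\to G$. If $R$ is its kernel, then we put $N=\Z_p\otimes R^{\rm ab}$. Let $\cM_\tau$ be the set of isomorphism classes of modules $A$ with $\Sigma A=0$ that, for some presentation, fit in an exact sequence
\[
0\to N^*\to\Lambda^{n+r}\to A\to0.
\]

{\it Profiles.} A \emph{profile} extending $\tau$ is a list $\pi=(I_i,\sigma_i,d_i)_{i=1}^s$ of local types and positive integers, in which all $I_i$ are cyclic and non-trivial, the first $r$ types are those of $\tau$, and $p\nmid\#I_i$ for $i>r$. It is \emph{$T$-large} if $d_i\ge T$ for all $i\le r$, and if for each $i>r$ the sum of the $d_j$ with $I_j$ conjugate to $I_i$ is at least $T$. We write $\cF_q(\pi)$ for the set of real $G$-fields over $\F_q(t)$ together with a numbering $v_1,\dots,v_s$ of their ramified places, such that $v_i$ has degree $d_i$ and type $(I_i,\sigma_i)$.

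\begin{theorem}\label{thm:main}
Let $\tau=(I_i,\sigma_i)_{i=1}^r$ be an admissible list of local types in $G$, with $p\mid\#I_i$ for all $i$. Then:
\begin{enumerate}[leftmargin=*,label={\upshape(\alph*)}]
\item if $F$ is a real $G$-field over $\Q$ or over $\F_q(t)$, and $\tau$ lists the types of its bad places, then $A_F\in\cM_\tau$;
\item there is a unique probability measure $\PP_\tau$ on $\cM_\tau$ such that $\PP_\tau(A)=\ia(A,A')\PP_\tau(A')$ for all $A$, $A'\in\cM_\tau$;
\item for every $\epsilon>0$ there is a number $T$ with the following property: if $\pi$ is a $T$-large profile extending $\tau$, if $q$ is allowed and sufficiently large in terms of $\pi$ and $\epsilon$, and if $\cF_q(\pi)\ne\emptyset$, then \eqref{eq:close} holds for $\cF_q(\pi)$, $\cM_\tau$ and $\PP_\tau$.
\end{enumerate}
\end{theorem}\noindent
Admissibility is no restriction, since $K$ has no unramified extension of degree $p$ in which $\infty$ splits. We expect the analogue of (c) over $\Q$ to hold, but we do not prove it; for $\#G=2$ it is the Cohen--Lenstra conjecture for real quadratic fields. Nor do we treat base fields that contain the $p$-th roots of unity.

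For $p\nmid\#G$, the distribution of class groups over $\F_q(t)$ for large $q$ is known from the work of Ellenberg, Venkatesh and Westerland \cite{EVW}, of Liu, Wood and Zureick-Brown \cite{LWZ}, and of Landesman and Levy \cite{LL}; roots of unity are treated in \cite{SW26}. For $G$ of order $p$, the heuristic of Gerth \cite{Gerth} describes what is left of the class group when the genus group is removed; see \cite{KP,Smith} for its proof over $\Q$. For abelian $G$, Liu \cite{Liu} proposed a distribution for submodules of certain quotients of the class group, which are modules over discrete valuation rings, and computed weighted moments over function fields. Koymans and Liu \cite{KL} studied the ranks of the remaining part. Theorem~\ref{thm:main} applies to all $G$, retains the entire $\Lambda$-module, and includes the units. Its part (a) is a close relative of the Tate sequence of Ritter and Weiss \cite{RW}, and we regard (b) and (c) as the new statements.

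In Section~\ref{sec:random} we show that the cokernel of a random map from a lattice to a free module is distributed according to $\ia$. This extends a theorem of Friedman and Washington \cite{FW}, and it shows that the total mass is finite without any classification of the modules. In Sections \ref{sec:relation} and~\ref{sec:arakelov} we count homomorphisms from such a cokernel, and from $A_F$, to a finite module. Both counts are given by the same expression in terms of cocycles. Sections \ref{sec:braids} and~\ref{sec:covers} supply the average of that expression over a family of fields, by the method of \cite{EVW,LWZ}, applied to Hurwitz spaces with marked ramification points. In Section~\ref{sec:moments} we compare moments, and in Section~\ref{sec:proofs} we deduce the results stated above.

\section{Random presentations}\label{sec:random}\noindent
In this section we express $\ia$ as a ratio of volumes, and then as a ratio of probabilities.

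We recall the definition from \cite[Theorem 1.2]{BL17}. A homomorphism with finite kernel and with image of finite index is an \emph{isogeny}, and its index is the index of the image divided by the order of the kernel. If $\Q_p\otimes A\cong\Q_p\otimes A'$, then there are module isogenies $A\leftarrow A''\to A'$. The compatible triples of endomorphisms form a ring $E$, and the maps $\End A\leftarrow E\to\End A'$ are isogenies on additive groups and on unit groups. The number $\ia(A,A')$ is the index of $E^\times\to\Aut A'$ divided by that of $E^\times\to\Aut A$.

For a $\Z_p$-algebra $E$ that is finitely generated as a $\Z_p$-module, let $u(E)$ be the probability that a Haar-random element of $E$ is a unit. Fix a finitely generated $\Q_p[G]$-module $V$ and a Haar measure $\mu$ on $\End V$. Conjugation preserves the trace form, and therefore also $\mu$. If $\Q_p\otimes A\cong V$, then $\End A$ has a unique Haar measure, denoted by $\vol$, that on torsion-free open subgroups is the pull-back of $\mu$. We have $\vol(\Aut A)=u(\End A)\vol(\End A)$.

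\begin{lemma}\label{lem:vol}
If $\Q_p\otimes A\cong\Q_p\otimes A'\cong V$, then $\ia(A,A')=\vol(\Aut A')/\vol(\Aut A)$.
\end{lemma}
\begin{proof}
Normalise the Haar measure on the ring $E$ of compatible triples in the same way. On each of the three rings, the measure restricts to a Haar measure on the unit group. The two isogenies of unit groups are measure-preserving isomorphisms between small open subgroups. The index of each is therefore the volume of its target divided by $\vol(E^\times)$.
\end{proof}

\begin{theorem}\label{thm:random}
Let $X_0$ be a lattice and $P_0$ a free module with $\Q_p\otimes P_0\cong(\Q_p\otimes X_0)\oplus V$. Put $X_n=X_0\oplus\Lambda^n$ and $P_n=P_0\oplus\Lambda^n$, and let $\mathcal N$ be the set of isomorphism classes of cokernels of injections $X_n\to P_n$, for all $n$. As $n\to\infty$, the distribution of the cokernel of a Haar-random element of $\Hom_\Lambda(X_n,P_n)$ converges to a probability measure on $\mathcal N$ that is proportional to $1/\vol(\Aut A)$.
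\end{theorem}
\begin{proof}
Fix $n$, and write $X=X_n$ and $P=P_n$. Almost every map $X\to P$ is injective. Let $\varphi$ be an injective one, with cokernel $\varpi\colon P\to A$. By the theory of projective covers, any two surjections $P\to A$ differ by an automorphism of $P$. The maps with cokernel isomorphic to $A$ therefore form the orbit of $\varphi$ under $\cG=\Aut X\times\Aut P$. We shall compute its measure.

Consider the complex
\begin{equation}\label{eq:complex}
\Hom_\Lambda(P,X)\xrightarrow{\ \partial_0\ }\End X\oplus\End P\xrightarrow{\ \partial_1\ }\Hom_\Lambda(X,P),
\end{equation}
with $\partial_0\gamma=(\gamma\varphi,\varphi\gamma)$ and $\partial_1(\beta,\alpha)=\alpha\varphi-\varphi\beta$. The map $\partial_0$ is injective, the kernel of $\partial_1$ is a ring $E$ with $E/\im\partial_0=\End A$, and the cokernel of $\partial_1$ has finite order $h(\varphi)$, since $\varphi$ splits over $\Q_p$. The stabiliser of $\varphi$ is $E^\times$.

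Let $b$ be the $\Z_p$-rank of $\Hom_\Lambda(X,P)$, and put $\cG_j=1+p^j(\End X\oplus\End P)$. By Hensel's lemma, for large $j$ the $\cG_j$-orbit of $\varphi$ is $\varphi+p^j\im\partial_1$, which has measure $p^{-jb}/h(\varphi)$. Since $\cG_j\cap E^\times=1+p^jE$, the $\cG$-orbit is the union of
\[
(\cG:\cG_jE^\times)=p^{jb}\,u(\End X)\,u(\End P)/u(E)
\]
disjoint sets of that measure.

Let $\theta$ be the probability that $1+\varphi\gamma$ is invertible for random $\gamma\colon P\to X$, and let $s_n(A)$ be the probability that a random map $P\to A$ is surjective. The map $E^\times\to\Aut A$ is onto, so $u(E)=u(\End A)\,\theta$. Sorting the elements $\alpha\in\End P$ according to $\varpi\alpha$, we also find $u(\End P)=s_n(A)\,\theta$. The orbit thus has measure
\begin{equation}\label{eq:orbit}
\frac{u(\End X_n)\,s_n(A)}{u(\End A)\,h(\varphi)}.
\end{equation}

We claim that $h(\varphi)/\vol(\End A)$ depends neither on $\varphi$ nor on $n$. Tensor \eqref{eq:complex} with $\Q_p$, and give each term the Haar measure for which the original lattice has volume $1$. These measures induce a Haar measure $\mu_\varphi$ on the homology $\End V$. For the induced measures $E$ has volume $h(\varphi)$, and hence so does $\End A$. Any other injection is of the form $\varphi'=\alpha\varphi\beta^{-1}$, with automorphisms $\alpha$ of $\Q_p\otimes P$ and $\beta$ of $\Q_p\otimes X$, and these give an isomorphism between the two complexes over $\Q_p$. On the middle term it is a conjugation, so it preserves the measure. On the outer terms it preserves the perfect trace pairing between them, so its two determinants are mutually inverse. Hence $\mu_{\varphi'}=\mu_\varphi$. Finally, replacing $\varphi$ by $\varphi\oplus{\rm id}_\Lambda$ changes neither $A$ nor $h(\varphi)$. This proves the claim.

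So \eqref{eq:orbit} equals $c\cdot u(\End X_n)\,s_n(A)/\vol(\Aut A)$, for a constant $c$. By the Krull--Schmidt theorem, $u(\End X_n)$ is a product of a fixed number of factors of the form $\prod_{i=1}^k(1-Q^{-i})$, with $k$ non-decreasing in $n$, so it has a positive limit. The set of cokernels that occur grows with $n$, and $s_n(A)$ increases to $1$. By monotone convergence, the limits of the numbers \eqref{eq:orbit} have sum $1$.
\end{proof}

\section{Relation modules}\label{sec:relation}\noindent
We now apply Section~\ref{sec:random} to the dual of a relation module. Let $\tau$ be an admissible list of $r$ local types, let $\rho\colon\Pi\to G$, $R$ and $N$ belong to a presentation with $n$ free generators, and put $m=n+r$. The group $R$ is free by the Kurosh subgroup theorem, so $N$ is a lattice.

Adjoining a free generator to $\Pi$ replaces $N$ by $N\oplus\Lambda$, as one sees by arranging that the new generator maps to $1\in G$. Any two presentations have a common enlargement of this kind. In the definition of $\cM_\tau$ it is therefore enough to use the enlargements of a single presentation.

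For a finitely generated $\Q_p[G]$-module $V'$ we have $\dim Z^1(\Gamma_i,V')=\dim V'$. Hence $\Hom_G(N,V')=H^1(\Pi,V')$ has dimension $(m-1)\dim V'+\dim V'^G$, and
\begin{equation}\label{eq:rational}
\Q_p\otimes N\cong\Q_p[G]^{m-1}\oplus\Q_p.
\end{equation}
Thus Theorem~\ref{thm:random} applies to $X_0=N^*$, $P_0=\Lambda^m$ and $V=\Q_p[G]/(\Sigma)$. The homomorphisms $N^*\to\Lambda^k$ are the maps $f\mapsto(\sum_gf(gy_j)g)_j$ with $y=(y_1,\dots,y_k)\in N^k$, and we write $A_y$ for the cokernel. Let $\lambda\colon N\to\Z_p^m$ be induced by the map from $\Pi$ to its largest torsion-free abelian quotient $\Z^m$. It is surjective, because $\tau$ is admissible.

\begin{lemma}\label{lem:norm}
Suppose that $y\in N^m$ defines an injection $N^*\to\Lambda^m$. Then $\Sigma A_y=0$ if and only if $\lambda(y_1),\dots,\lambda(y_m)$ form a basis of $\Z_p^m$.
\end{lemma}
\begin{proof}
We have $\Sigma A_y=0$ if and only if $(N^*)^G$ maps onto $(\Lambda^m)^G=\Z_p^m\Sigma$. By \eqref{eq:rational} and the surjectivity of $\lambda$, the elements of $(N^*)^G$ are the maps $f\lambda$ with $f\colon\Z_p^m\to\Z_p$ linear. The image of $f\lambda$ is $(f(\lambda(y_j))\Sigma)_j$.
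\end{proof}\noindent
From now on $M$ denotes a finite module, and $W=\Hom(M,\Q_p/\Z_p)$ its dual. Let $Z_i\subset Z^1(\Gamma_i,W)$ be the image of $Z^1(\Gamma_i,\Z[G]\otimes W)$ under the augmentation. By Shapiro's lemma, $Z_i$ consists of the cocycles whose class is a corestriction from $\ker(\Gamma_i\to G)$. Put
\[
\kappa(M)=\prod_{i=1}^r\#W/\#Z_i .
\]
Let $Z(W)$ be the group of cocycles $z\colon\Pi\to W$ with $z|\Gamma_i\in Z_i$ for all $i$. Each $z$ induces a module homomorphism $N\to W$, and we let $Z(y,W)\subset Z(W)$ consist of those $z$ that vanish on all $y_j$.

\begin{proposition}\label{prop:hommodel}
For $y\in N^k$ we have $\#\Hom_\Lambda(A_y,M)=(\#W)^{k-m}\kappa(M)\,\#Z(y,W)$.
\end{proposition}
\begin{proof}
The group $\Hom_\Lambda(A_y,M)$ is dual to $(A_y\otimes W)_G$. The latter is the cokernel of the map $\Hom(N,W)\to W^k$ that sends $f$ to the values at the $y_j$ of its norm $\sum_gg^{-1}fg$.

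A cocycle on a free product may be prescribed freely on the factors. So $Z(W)$ has order $(\#W)^m/\kappa(M)$, and it is the image of $Z^1(\Pi,\Z[G]\otimes W)$. Since $H^2(G,\Z[G]\otimes W)=0$, that group of cocycles restricts onto $\Hom_G(N,\Z[G]\otimes W)$, whose image in $\Hom_G(N,W)$ is the group of norms. Hence $(A_y\otimes W)_G$ is also the cokernel of the map $Z(W)\to W^k$, $z\mapsto(z(y_j))_j$. The kernel of this map is $Z(y,W)$.
\end{proof}

\section{Arakelov class groups}\label{sec:arakelov}\noindent
This section contains the arithmetic counterpart of Proposition~\ref{prop:hommodel}.

Let $F$ be a real $G$-field, $S_\infty$ its set of places above $\infty$, and $\Id_F$ the group of fractional ideals of $\cO_F$. The \emph{Arakelov class group} $\Pic^0_F$ is the group of elements of degree $0$ in $\Id_F\times\R^{S_\infty}$, modulo the image of $F^\times$ under the valuations. It is compact. It is killed by $\Sigma$, because $\Pic^0_K=0$. Note that $F$ contains no primitive $p$-th root of unity.

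Let $\tau$ list the types of the bad places $v_1,\dots,v_r$ of $F$. Let $F'$ be the maximal unramified abelian $p$-extension of $F$ in which $S_\infty$ splits completely, and put $\Delta_F=\Gal(F'/K)$. If $w\mid v_i$ has inertia group $I_i$ and Frobenius $\sigma_i$, then $\Gamma_i$ is dense in $\Gal(F_w^{\rm nr}/K_{v_i})$. We obtain a map $\Gamma_i\to\Delta_F$, well defined up to conjugation by $\Gal(F'/F)$ once $w$ is chosen. Let $Z(F,W)$ be the group of cocycles $\Delta_F\to W$ whose pull-back to each $\Gamma_i$ lies in $Z_i$.

\begin{proposition}\label{prop:homfield}
We have $\#\Hom_\Lambda(A_F,M)=\kappa(M)\,\#Z(F,W)$.
\end{proposition}
\begin{proof}
Let $S$ be a finite $G$-stable set of primes that generates $\Cl_F$. By the $S$-unit theorem, $\Pic_F^0$ is the kernel of $\cO_{F,S}^\times\otimes\R/\Z\to(\R/\Z)^S$. Its dual is therefore the cokernel of $\Z^S\to\Hom(\cO_{F,S}^\times,\Z)$. As $F^\times$ has no $p$-torsion, we obtain
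\[
\Hom_{\Z_p}(A_F,M)=\ker(\cO_{F,S}^\times\otimes M\to M^S)=\ker(F^\times\otimes M\to\Id_F\otimes M).
\]
Put $M(1)=M\otimes\Z_p(1)$. We have $H^0(F,M(1))=0$, so Kummer theory and the inflation-restriction sequence give $H^1(K,M(1))=(F^\times\otimes M)^G$. Thus $\Hom_\Lambda(A_F,M)$ is the Selmer group of $M(1)$ with no condition at $\infty$, and with the condition at a finite place $v$ that the restriction to $F_w$ lie in $\cO_w^\times\otimes M$, where $w\mid v$.

Under local duality the annihilator of $\cO_w^\times\otimes M$ is $H^1_{\rm nr}(F_w,W)$. The dual local condition $L_v\subset H^1(K_v,W)$ is therefore the corestriction of $H^1_{\rm nr}(F_w,W)$, and $L_\infty=0$. If a finite place $v$ is not bad, then $\Gal(F_w^{\rm nr}/K_v)$ has cohomological $p$-dimension $1$, so that $L_v=H^1_{\rm nr}(K_v,W)$. If $v=v_i$, then $L_v$ is the group of classes of elements of $Z_i$, and $\#L_v/\#H^0(K_v,W)=\#Z_i/\#W$. A class that satisfies all these conditions is inflated from $\Delta_F$. Hence the dual Selmer group is $Z(F,W)$ modulo coboundaries, and has order $\#Z(F,W)\cdot\#W^G/\#W$.

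The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} states that the order of the Selmer group of $W$, divided by that of $M(1)$, is
\[
\frac{\#H^0(K,W)}{\#H^0(K,M(1))}\prod_v\frac{\#L_v}{\#H^0(K_v,W)}.
\]
This equals $\#W^G/(\#W\cdot\kappa(M))$, and the proposition follows.
\end{proof}\noindent
For $M=\F_p$ all $Z_i$ and $Z(F,W)$ vanish, so $\Hom_\Lambda(A_F,\F_p)$ has dimension $r$, as asserted in the introduction. Part (b) of the next lemma is a well-known counting argument of Lov\'asz.

\begin{lemma}\label{lem:determine}
Let $A$ and $A'$ be modules. Then:
\begin{enumerate}[leftmargin=*,label={\upshape(\alph*)}]
\item if $A/p^jA\cong A'/p^jA'$ for all $j$, then $A\cong A'$;
\item if $\#\Hom_\Lambda(A,M)=\#\Hom_\Lambda(A',M)$ for all finite $M$, then $A\cong A'$;
\item there is a number $j$, depending only on $A$, such that $\Q_p\otimes A\cong\Q_p\otimes A'$ and $A/p^jA\cong A'/p^jA'$ together imply $A\cong A'$.
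\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because an inverse limit of non-empty finite sets is non-empty. In (b), M\"obius inversion over submodules shows that $A$ and $A'$ have equally many surjections to each $M$. So $A/p^jA$ and $A'/p^jA'$ surject onto each other, and (a) applies. In (c), if $p^{j-1}$ kills the torsion of $A$, then the torsion submodules of $A$ and $A'$ have the same order. By the Jordan--Zassenhaus theorem this leaves finitely many possibilities for $A'$, and by (a) a larger $j$ tells them apart.
\end{proof}

\begin{theorem}\label{thm:support}
We have $A_F\in\cM_\tau$.
\end{theorem}
\begin{proof}
Extend the maps $\Gamma_i\to\Delta_F$ to a surjection $\Pi\to\Delta_F$, and use the induced presentation $\Pi\to G$. Let $y_1,\dots,y_k$ generate the kernel of $N\to\Gal(F'/F)$. That kernel has finite index, so $N^*\to\Lambda^k$ is injective. We have $Z(y,W)=Z(F,W)$ for all $W$. Propositions \ref{prop:hommodel} and~\ref{prop:homfield} and Lemma~\ref{lem:determine}(b) now give $A_y\oplus\Lambda^m\cong A_F\oplus\Lambda^k$. Hence there is a surjection $\Lambda^{k+m}\to A_F\oplus\Lambda^k$ with kernel $N^*$. The inverse image of $A_F$ is a direct complement of a copy of $\Lambda^k$, so it is isomorphic to $\Lambda^m$.
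\end{proof}

\section{Orbits of pure braids}\label{sec:braids}\noindent
We shall need the components of Hurwitz spaces in which a point is marked above every branch point. This section gives the group theory. The argument adapts that of Conway and Parker (see the appendix of \cite{FV}), in the form given by Ellenberg, Venkatesh and Westerland \cite{Wood}. Related results on racks and ordered branch points are in \cite{Shu}.

Let $H$ be a finite group. A \emph{Schur cover} of $H$ is a central extension $1\to Y\to\hat H\to H\to1$ for which the induced map $H_2(H,\Z)\to Y$ is an isomorphism. Fix one, as well as elements $h_1,\dots,h_d\in H$ and lifts $\hat h_1,\dots,\hat h_d\in\hat H$.

For a coset $a=x\langle h_i\rangle$ put $\varepsilon(a)=xh_ix^{-1}$ and $\hat\varepsilon(a)=x\hat h_ix^{-1}$. Note that $\varepsilon(a)a=a$. We call a tuple of cosets \emph{generating} if their images under $\varepsilon$ generate $H$. Let $\Xi$ be the set of generating tuples $(a_i)\in\prod_iH/\langle h_i\rangle$ with $\varepsilon(a_1)\cdots\varepsilon(a_d)=1$. We regard $a_i$ as the value of the $i$-th strand of a braid. Braids act on neighbouring entries by the move $(a,b)\mapsto(\varepsilon(a)b,a)$ and its inverse, each strand keeping its own set of cosets. The pure braid group then acts on $\Xi$, and preserves
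\[
\inv(a_1,\dots,a_d)=\hat\varepsilon(a_1)\cdots\hat\varepsilon(a_d)\in Y.
\]

\begin{proposition}\label{prop:braid}
There is a number $T(H)$ with the following property. If the conjugacy classes that contain $h_i$ for at least $T(H)$ indices $i$ generate $H$, and if $h_1\cdots h_d\in[H,H]$, then $\inv$ induces a bijection from the set of pure braid orbits on $\Xi$ to $Y$.
\end{proposition}
\begin{proof}
Let $\gamma_1,\dots,\gamma_k$ represent conjugacy classes that generate $H$. There are finitely many such choices, so it suffices to prove the conclusion when each of these classes occurs sufficiently often. We call the corresponding strands \emph{frequent} and the others \emph{rare}. Conjugating $h_i$ and $\hat h_i$ gives an isomorphic situation, and changing a lift translates $\inv$. We may therefore assume that each frequent $h_i$ is one of the $\gamma_j$, with a lift depending only on $j$. Put $D_j=H/\langle\gamma_j\rangle$, let $D$ be the disjoint union of the $D_j$, and let $e=\#H$.

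\emph{Step 1: blocks.} Suppose that $e+1$ strands of a generating tuple have the same value $a\in D_j$. Move $e$ of them to the left end without changing their values. This changes the other strands by powers of $\varepsilon(a)$. One of those has value $a$, so they still form a generating tuple. Since $\varepsilon(a)^e=1$, the block of $e$ strands can be passed to any position without changing any value. Passing it around a strand of value $b$ changes its common value to $\varepsilon(b)a$, and changes nothing else. So the block can be given any value in $D_j$. By the pigeonhole principle, this applies whenever sufficiently many strands take their values in $D_j$.

\emph{Step 2: frequent strands.} Let $\mathfrak M$ be the monoid of words in $D$ modulo braid moves, and let $U$ be the group with the same presentation. Both are graded by $\Z^k$. Write $\mathfrak M_\nu$ for the finite set of generating elements of degree $\nu$. By Step 1, if all entries of $\nu$ are large, then multiplication by any $a\in D$ maps $\mathfrak M_\nu$ onto $\mathfrak M_{\nu+\deg a}$. The numbers $\#\mathfrak M_\nu$ are then non-increasing, so these maps are bijective once all entries of $\nu$ are large enough. The element $z=\prod_{a\in D}a^e$ is central and is divisible by every $a\in D$, whence $U=\mathfrak M[z^{-1}]$. It follows that for such $\nu$ the set $\mathfrak M_\nu$ maps bijectively to the set $U_\nu$ of elements of degree $\nu$ in $U$.

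Conjugation by $x\in U$ sends the generator $a$ to the generator $\varepsilon(x)a$. Hence $\varepsilon\colon U\to H$ is a central extension, and $U^{\rm ab}=\Z^k$. By the five-term exact sequence, $H_2(H,\Z)$ surjects onto the kernel $Y'$ of $U\to H\times\Z^k$. The composite $H_2(H,\Z)\to Y'\to Y$, where the second map is $\hat\varepsilon$, is an isomorphism, so $\hat\varepsilon$ maps $Y'$ isomorphically to $Y$. Moreover, $\varepsilon(U_\nu)$ is a coset of $[H,H]$. We conclude that $\hat\varepsilon$ maps $\mathfrak M_\nu$ bijectively onto the inverse image of that coset in $\hat H$.

\emph{Step 3: rare strands.} Take an element of $\Xi$. Repeated use of Step 1 puts the word $z$ at its left end. Then move the rare strands to the right end, in their original order. The frequent strands now form a generating tuple by themselves.

Let $b\in D$, and consider a rare strand with value $c$. By Step 1 we can give the last frequent strand any value in the set $D_j$ containing $b$, while the other frequent strands remain generating. Pass it across the intervening rare strands without changing them, choosing its value so that it arrives with value $b$. A full twist changes $c$ to $\varepsilon(b)c$. Now pass it back, again without changing rare strands. As $\varepsilon(D)$ generates $H$, all rare strands can in this way be given the trivial coset as their value.

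Among tuples of this shape, Step 2 shows that $\inv$ takes all values in $Y$, and that it determines the frequent part up to braids. So $\inv\colon\Xi\to Y$ is surjective, and two elements with the same image are related by a braid that fixes each rare index and permutes the indices belonging to each $D_j$.

\emph{Step 4: pure braids.} Fix an element of $\Xi$, and call two strands equivalent if they are equal, or if their transposition is induced by a braid that fixes the tuple. This is an equivalence relation, and it is preserved when the tuple is moved by a braid. Two strands with the same value in $D_j$ are equivalent: bring them together, and apply the basic move. Given any two strands belonging to $D_j$, form a block that contains neither. By Step 1 the block can be given the value of either of them, so they are equivalent. Hence the braid found in Step 3 can be corrected to a pure one.
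\end{proof}

\section{Counting covers}\label{sec:covers}\noindent
In this section $H\to G$ is a surjection whose kernel $B$ is a finite abelian $p$-group. We determine the average number of surjections $\Delta_F\to H$ over $G$.

A \emph{lift} of a local type $(I,\sigma)$ is a homomorphism $\Gamma\to H$ over $G$. Equivalently, it is a local type $(\tilde I,\tilde\sigma)$ in $H$ that maps to $(I,\sigma)$, with $\tilde I\to I$ bijective. If $p\nmid\#I$, then $H^2(\Gamma,B)=0$ and $\#Z^1(\Gamma,B)=\#B$, so there are exactly $\#B$ lifts.

Fix a compatible system of roots of unity in $\bar\F_q$. The \emph{monodromy} at a point of a tame Galois cover is the generator of its stabiliser that acts on the tangent space by the chosen root of unity. Let $\pi$ be a profile, and choose generators $g_i$ of the $I_i$. Denote by $c_q(G)$ the number of isomorphism classes of tuples $(C,y_\infty,y_1,\dots,y_s)$ of the following kind. The curve $C$ is a connected $G$-cover of the projective line over $\F_q$, branched at exactly $s$ places, all finite, and $y_\infty$ is a rational point above $\infty$. The points $y_i\in C(\bar\F_q)$ lie above distinct places, of degrees $d_i$; they have monodromy $g_i$, and satisfy $\sigma_i\Fr^{d_i}y_i=y_i$. Given lifts of all $s$ types, define $c_q(H)$ in the same way.

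\begin{proposition}\label{prop:count}
There is a number $T$, depending only on $H\to G$, with the following property. If $\pi$ is $T$-large, and the lifts of its first $r$ types form an admissible list in $H$, then $c_q(H)/c_q(G)\to1$ as $q\to\infty$ through allowed prime powers with $c_q(G)\ne0$.
\end{proposition}
\begin{proof}
Put $d=\sum d_i$. Let $u$ be an inverse of $q$ modulo $p$ and modulo the orders of the Schur covers of $G$ and $H$. If a point has monodromy $g$, then its image under $\Fr$ has monodromy $g^u$. Let $\tilde g_i\in\tilde I_i$ lift $g_i$, and put $h_{i,j}=\tilde g_i^{u^j}$ for $0\le j<d_i$. Since $c_q(G)\ne0$, conjugation by $\tilde\sigma_i$ raises $\tilde g_i$ to the power $q^{d_i}$.

Consider connected $H$-covers of the projective line with $d$ ordered finite branch points, unramified elsewhere, with a point above $\infty$, and with a point $y_{i,j}$ of monodromy $h_{i,j}$ above each branch point. These objects have no non-trivial automorphisms. Their moduli scheme $\mathcal H$ is finite \'etale over the ordered configuration space of $d$ points on the affine line, over a cyclotomic extension of $\Z[1/\#H]$. Indeed, it is obtained from the Hurwitz scheme of \cite[\S11]{LWZ} by choosing points in the reduced ramification locus, which is finite \'etale over the base. Over $\mathbb C$ a fibre is the set $\Xi$ of Section~\ref{sec:braids}, with its pure braid action. The components over $\mathbb C$ and over $\bar\F_q$ correspond, by \cite[Proposition 7.7]{EVW}.

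Let $\Phi$ send a marked cover over $\bar\F_q$ to its Frobenius conjugate, with the markings
\[
y'_{i,j+1}=\Fr y_{i,j}\quad(j<d_i-1),\qquad y'_{i,0}=\tilde\sigma_i\Fr y_{i,d_i-1}.
\]
This defines an $\F_q$-form of $\mathcal H$ with $c_q(H)$ rational points. If $b(H)$ is the number of components stable under $\Phi$, then the Lang--Weil estimate gives $c_q(H)=q^d(b(H)+O(q^{-1/2}))$, with a constant depending only on $H$ and $d$. The same applies to $G$, and $b(G)\ge1$. It remains to show that $b(H)=b(G)$.

We first check the hypotheses of Proposition~\ref{prop:braid}. For each $i$, the conjugacy class of some generator of $\tilde I_i$ contains at least $T/\#G$ of the $d$ elements $h_{i',j}$. For $i>r$ this uses that lifts of conjugate subgroups of order prime to $p$ are conjugate. These classes generate the normal closure $H'$ of all the $\tilde I_i$. Since $c_q(G)\ne0$, the group $H'$ surjects onto $G$. So $H/H'$ is a $p$-group, and it is trivial by admissibility. Next, the image of $\prod h_{i,j}$ in $H^{\rm ab}$ equals its own $u$-th power. It has $p$-power order, because it vanishes in $G^{\rm ab}$. As $u\not\equiv1\bmod p$, it is trivial. For large $T$, the components are thus classified by $\inv$, both for $H$ and for $G$.

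The invariant can be described in any characteristic prime to $\#H$. The affine line has no non-trivial connected tame covers. A marked cover therefore lifts uniquely to an $\hat H$-cover, with no new finite branch points, that has monodromy $\hat h_{i,j}$ above each $y_{i,j}$. The monodromy of this lift above $\infty$ is $\inv^{-1}$. It is locally constant on $\mathcal H$, since tame covers deform uniquely with their branch points. Applying $\Phi$ raises all monodromies to the power $u$, reorders them, and conjugates some by $\tilde\sigma_i$. The results differ from the prescribed $\hat h_{i,j}$ by elements of $Y$ that do not depend on the cover. Twisting by a $Y$-cover to correct this, we find
\begin{equation}\label{eq:affine}
\inv(\Phi\xi)=\inv(\xi)^u\cdot c
\end{equation}
for all marked covers $\xi$, with a fixed $c\in Y$.

Since $u\not\equiv1\bmod p$, the map \eqref{eq:affine} has exactly one fixed point on the $p$-part of $Y$. The same holds for $G$. On the parts of order prime to $p$, the map $H_2(H,\Z)\to H_2(G,\Z)$ is an isomorphism. We may therefore choose $\hat H$ and the $\hat h_{i,j}$ so that, modulo $p$-parts of the kernels, they are pulled back from the corresponding choices for $G$. The prime-to-$p$ part of the invariant of an $H$-cover is then that of its quotient by $B$. Passing to this quotient commutes with $\Phi$. So the two maps \eqref{eq:affine} agree on the prime-to-$p$ parts, and $b(H)=b(G)$.
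\end{proof}

\begin{corollary}\label{cor:average}
Let $\cZ$ be a set of admissible lifts of $\tau$ to $H$ that is stable under conjugation by $B^r$, and let $\pi$ be $T$-large, with $T$ as in Proposition~\ref{prop:count}. As $q\to\infty$, the average over $\cF_q(\pi)$ of the number of surjections $\Delta_F\to H$ over $G$ whose pull-backs to $\Gamma_1,\dots,\Gamma_r$ form an element of $\cZ$ tends to $\#\cZ/(\#B)^r$.
\end{corollary}
\begin{proof}
Fixing a place of $\bar K$ above $\infty$ identifies real $G$-fields with pairs $(C,y_\infty)$. All elements of $\cF_q(\pi)$ admit the same number of markings $y_1,\dots,y_s$ if the generators $g_i$ are left free. It therefore suffices to average over the tuples counted by $c_q(G)$, for each choice of generators. A surjection $\Delta_F\to H$ over $G$ is the same as an $H$-cover that is \'etale over $C$, with a rational point above $y_\infty$. Such a cover has $\#B$ points above each $y_i$, and each of them determines a lift of the $i$-th type. The required average is thus $(\#B)^{-s}\sum c_q(H)/c_q(G)$, where the sum runs over the $\#\cZ\cdot(\#B)^{s-r}$ lifts of the $s$ types whose first $r$ members form an element of $\cZ$.
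\end{proof}\noindent
For $r=0$, homological stability makes the convergence uniform.

\begin{proposition}\label{prop:uniform}
Suppose that $H$ has no quotient of order $p$. The average over a non-empty family $\cF_q(\mathbf d)$ of the number of surjections $\Delta_F\to H$ over $G$ tends to $1$ as the minimum of $q$ and all $d_C$ tends to infinity.
\end{proposition}
\begin{proof}
The average is the quotient of the numbers of $\F_q$-points on two Hurwitz schemes with unordered branch points, one for $H$ and one for $G$. Both are smooth of dimension $d=\sum d_C$.

Fix conjugacy classes $c_1,\dots,c_k$ that generate $H$. Let ${\rm CHur}_\nu$ be the space of connected pointed $H$-covers of a disc with $\nu_j$ branch points of class $c_j$. By \cite[Theorem 1.4.1]{LL}, there are constants $\alpha$, $\beta$ such that increasing $\nu_j$ by $1$ does not change $H_i({\rm CHur}_\nu,\Z)$ if $\nu_j>\alpha i+\beta$. The space ${\rm CHur}_\nu$ has the homotopy type of a complex with at most $(2\#H)^{\sum\nu_j}$ cells \cite[\S2]{EVW}. Hence the $i$-th Betti number of any component is at most $\gamma^{i+1}$, where $\gamma$ depends only on $H$. The same bound holds over $\bar\F_q$, by the comparison in \cite[\S7]{EVW}. The trace formula, Poincar\'e duality and Deligne's bounds now show that for $q>4\gamma^2$ every Frobenius-stable component has $q^d(1+O(q^{-1/2}))$ points, uniformly in $\mathbf d$. The same is true for $G$.

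It remains to see that the two schemes have equally many stable components when all $d_C\ge T$, with $T$ as in Proposition~\ref{prop:count}. If $l\equiv1$ modulo a suitable positive integer, then $q^l$ is allowed and gives the same stable components as $q$. The family $\cF_{q^l}(\mathbf d)$ is partitioned according to finitely many $T$-large profiles. By Corollary~\ref{cor:average}, the average over it tends to $1$ as $l\to\infty$. It also tends to the quotient of the two numbers of stable components.
\end{proof}

\section{Moments}\label{sec:moments}\noindent
We now compare the families of fields with the random modules of Section~\ref{sec:relation}.

Fix a presentation for $\tau$, and enlarge it by generators mapping to $1$ until it has $n$ free generators. Choose $y\in N^m$ at random, subject to the condition $\mathcal E$ that the $\lambda(y_j)$ form a basis of $\Z_p^m$. This condition has probability $\eta_m$. Denote the resulting random module $A_y$ by $A^{(n)}$.

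A cocycle with values in $W$ is the same as a homomorphism to $W\rtimes G$ over $G$. For a subgroup $H\subset W\rtimes G$ that surjects onto $G$, let $\cZ_H$ be the set of elements of $\prod_iZ_i$ that define an admissible lift of $\tau$ to $H$. It is stable under conjugation by $(H\cap W)^r$. Put
\[
\mathfrak m(M)=\kappa(M)\sum_H\frac{\#\cZ_H}{\#(H\cap W)^r}.
\]

\begin{proposition}\label{prop:moments}
Let $M$ be a finite module. Then:
\begin{enumerate}[leftmargin=*,label={\upshape(\alph*)}]
\item the expectation of $\#\Hom_\Lambda(A^{(n)},M)$ tends to $\mathfrak m(M)$ as $n\to\infty$;
\item there is a number $T$ such that, for every $T$-large profile $\pi$ extending $\tau$, the average of $\#\Hom_\Lambda(A_F,M)$ over $\cF_q(\pi)$ tends to $\mathfrak m(M)$ as $q\to\infty$;
\item if $r=0$, then its average over $\cF_q(\mathbf d)$ tends to $\mathfrak m(M)$ as the minimum of $q$ and all $d_C$ tends to infinity.
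\end{enumerate}
\end{proposition}
\begin{proof}
(a) By Proposition~\ref{prop:hommodel}, we need the expectation of $\#Z(y,W)$. Let $z\in Z(W)$ correspond to a homomorphism $\Pi\to W\rtimes G$ with image $H$, and put $B=H\cap W$. Then $z(N)=B$, so a random $y\in N^m$ is killed by $z$ with probability $(\#B)^{-m}$. Given this, the $y_j$ are independent and uniform in $\ker(z|N)$. The cokernel of the map $\ker(z|N)\to\F_p^m$ induced by $\lambda$ is the largest elementary abelian $p$-quotient of $H$ in which the lifted inertia groups vanish. So $\mathcal E$ has conditional probability $\eta_m$ if $(z|\Gamma_i)_i\in\cZ_H$, and $0$ otherwise. In the first case $z$ contributes $(\#B)^{-m}$ to the expectation.

Given $H$ and an element of $\cZ_H$, each of the $n$ free generators has $\#B$ possible images in $H$. As $n\to\infty$, a proportion tending to $1$ of these choices gives image equal to $H$. Since $m=n+r$, part (a) follows.

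(b), (c) By Proposition~\ref{prop:homfield}, we need the average of $\#Z(F,W)$. Sort the cocycles by the image $H$ of the corresponding map $\Delta_F\to W\rtimes G$. The resulting lift of $\tau$ is always admissible, since otherwise $K$ would have an unramified extension of degree $p$ in which $\infty$ splits. Now apply Corollary~\ref{cor:average} or Proposition~\ref{prop:uniform} to each $H$.
\end{proof}\noindent
The following lemma is a case of the general theory of Sawin and Wood \cite{SW22}. We include the short proof. We write $\Sur$ for the set of surjective homomorphisms.

\begin{lemma}\label{lem:moments}
Let $A_1,A_2,\dots$ be random finite modules over $\Lambda/p^j\Lambda$. Suppose that for each finite module $M$ over this ring the expectation of $\#\Sur(A_k,M)$ has a limit, and that this limit is at most $c(\#M)^c$, with $c$ independent of $M$. Then for every $E$ the probability that $A_k\cong E$ has a limit, which is determined by these limits.
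\end{lemma}
\begin{proof}
For a semisimple module $J=\bigoplus_SS^{i_S}$ put $Q_S=\#\End S$ and $w(J)=\prod_S(-1)^{i_S}Q_S^{i_S(i_S-1)/2}$. Let $b_J(A)$ be the number of pairs consisting of a surjection $f\colon A\to E$ and a submodule of $\ker f$ with quotient isomorphic to $J$. For given $f$, the number of such submodules is a product of Gaussian binomial coefficients. For $a\ge1$ one has
\[
\sum_{i=0}^l(-1)^iQ^{i(i-1)/2}\binom ai_Q=(-1)^lQ^{l(l+1)/2}\binom{a-1}l_Q,
\]
which is bounded in absolute value by the first omitted term. For $a=0$ the sum is $1$. Taking for $a$ the multiplicities in the largest semisimple quotient of $\ker f$, we obtain
\[
\Bigl|\#{\rm Isom}(A,E)-\sum_{\max i_S\le l}w(J)b_J(A)\Bigr|\le\sum_{\max i_S=l+1}|w(J)|\,b_J(A).
\]
If $E_\xi$ denotes the extension with class $\xi$, then
\[
\#\Aut J\cdot\#\Hom(E,J)\cdot b_J(A)=\sum_{\xi\in\Ext^1(E,J)}\#\Sur(A,E_\xi).
\]
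So the expectation of $b_J(A_k)$ has a limit $b_J$ that is determined by the given limits, and $|w(J)|\,b_J\le c'(\#J)^{c'}\prod_SQ_S^{-i_S^2/2}$ with $c'$ independent of $J$. This is summable over $J$. Let first $k$ and then $l$ tend to infinity.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}\noindent
We first prove the two theorems, and then compute the measure in some special cases.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) is Theorem~\ref{thm:support}.

Apply Theorem~\ref{thm:random} to $X_0=N^*$ and $P_0=\Lambda^m$. The set $\cM_\tau$ is the subset of $\mathcal N$ defined by $\Sigma A=0$. By Lemma~\ref{lem:norm}, it has limiting measure $\eta_\infty>0$. The distribution of $A^{(n)}$ therefore converges to a probability measure $\PP_\tau$ on $\cM_\tau$ that is proportional to $1/\vol(\Aut A)$. By Lemma~\ref{lem:vol} it has the property in (b), and uniqueness is clear.

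Suppose that (c) fails for some $\epsilon$. Then for every $k$ there is a $k$-large profile $\pi_k$ for which \eqref{eq:close} fails for arbitrarily large $q$. There are countably many finite modules. By Proposition~\ref{prop:moments}(b), we can choose such values $q_k$ so large that, for every $M$, the average of $\#\Hom_\Lambda(A_F,M)$ over $\cF_{q_k}(\pi_k)$ tends to $\mathfrak m(M)$. By Proposition~\ref{prop:moments}(a) and M\"obius inversion, the average of $\#\Sur(A_F,M)$ has the same limit as the expectation of $\#\Sur(A^{(n)},M)$.

In the notation of Theorem~\ref{thm:random}, a given surjection $P_n\to M$ kills the image of the summand $\Lambda^n$ of $X_n$ with probability $(\#M)^{-n}$. The common limit is therefore at most $\#\Hom_\Lambda(P_0,M)/\eta_\infty$, and Lemma~\ref{lem:moments} applies. It shows that $A_F/p^jA_F$ and $A^{(n)}/p^jA^{(n)}$ have the same limiting distribution, for every $j$. By (a) and Lemma~\ref{lem:determine}(c), the proportion of $F\in\cF_{q_k}(\pi_k)$ with $A_F\cong A$ tends to $\PP_\tau(A)$ for every $A\in\cM_\tau$. Since $\PP_\tau$ is a probability measure on a countable set, the sum in \eqref{eq:close} tends to $0$. This is a contradiction.
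\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
The empty list is admissible, because $G$ is generated by elements of order prime to $p$. So (a) is the case $r=0$ of Theorem~\ref{thm:main}(b). Part (b) follows from the argument just given, with Proposition~\ref{prop:moments}(c) in place of~(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
We compute with $A^{(n)}$, where now $m=n$, and let $n\to\infty$.

(a) The module $A_y$ is torsion-free if and only if the $y_j$ generate $N$, and this implies $\mathcal E$. If $\#\Hom_\Lambda(N,S)=(\#\End S)^{a_S}$, then $m$ random elements generate $N$ with probability
\[
\prod_S\prod_{i=1}^{a_S}\left(1-\frac{\#\Hom_\Lambda(N,S)}{(\#S)^m(\#\End S)^i}\right).
\]
Divide by $\eta_m$, and use the exact sequence
\[
0\to Z^1(G,S)\to S^m\to\Hom_\Lambda(N,S)\to H^2(G,S)\to0.
\]

(b) We need the probability that $A_y^*$, which is the kernel of $y\colon\Lambda^m\to N$, is cyclic. We have $\Lambda=P_+\oplus P_-$, where $P_\pm$ are induced from the two characters of a subgroup of order $2$. Let $\Z_p^-$ denote the sign character of $G$. There is an exact sequence $0\to\Z_p^-\to P_-\to P_+\to\Z_p\to0$. Since $N$ is a second syzygy of $\Z_p$, Schanuel's lemma and \eqref{eq:rational} give $N\cong P_+^m\oplus P_-^{m-2}\oplus\Z_p^-$. The condition $\mathcal E$ says that the component $P_+^m\to P_+^m$ of $y$ is invertible. Eliminating that component leaves a Haar-random map $P_-^m\to P_-^{m-2}\oplus\Z_p^-$ with the same kernel.

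Let $\zeta$ be a primitive $p$-th root of unity, and put $O=\Z_p[\zeta]=P_+/\Sigma P_+$ and $O^+=\Z_p[\zeta+\zeta^{-1}]$. Then $P_-$ is the fibre product of $\Z_p^-$ and $(1-\zeta)O$ over $\F_p$, and $\End P_-$ is the fibre product of $\Z_p$ and $O^+$ over $\F_p$. Our map thus consists of two $(m-2)\times m$ matrices, over $\Z_p$ and over $O^+$, with a common reduction, and one further row for the first matrix. Almost surely, the kernels of the two matrices have ranks $1$ and $2$, so they reduce to a line and a plane in $\F_p^m$. If the line lies in the plane, then $A_y^*\cong P_-\oplus O\cong\Lambda/(\Sigma)$. Otherwise $A_y^*\cong\Z_p^-\oplus O^2$, which is not cyclic.

The kernel of the common reduction has dimension $k+2$ with limiting probability $\eta_\infty/(p^{k(k+2)}\eta_k\eta_{k+2})$. Given the reduction, the line and the plane are independent and uniformly distributed in that kernel. The line therefore lies in the plane with probability $(p^2-1)/(p^{k+2}-1)$.
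\end{proof}

\begin{example}
Let $G$ have order $p$, so that every ramified place is bad, of type $(G,1)$. Put $O=\Lambda/(\Sigma)=\Z_p[\zeta]$. The kernel of $\Lambda\to O$ is $\Z_p$, and for every $k\ge1$ the kernel of $\Lambda\to O/(1-\zeta)^k$ is $\Z_p\oplus O$. It follows that $\cM_\tau$ consists of the modules $O\oplus E$, where $E$ is a finite $O$-module whose minimal number of generators is $r-1$. This is genus theory. The automorphism group of $O\oplus E$ is $E\rtimes(O^\times\times\Aut E)$, so $\PP_\tau(O\oplus E)$ is proportional to $1/(\#E\cdot\#\Aut E)$. In this case Theorem~\ref{thm:main} is the function field form of Gerth's heuristic \cite{Gerth} for a fixed number of ramified places.
\end{example}

\end{document}
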